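\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,centering,margin=25mm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A polynomial bound in the density of hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in the real quadratic family every parameter interval of length $\eps$ contains a map with an attracting cycle of period at most $C\eps^{-3}$. The same bound holds in a large class of symmetric unimodal families, including $|x|^\ell+c$ for every real $\ell>1$, the sine family, and families with a flat critical point. The proof uses real variables only. It rests on a uniform transversality estimate for all repelling cycles, obtained from a Volterra equation with a non-negative kernel.
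\end{abstract}

\section{Introduction}
Transversality describes how a single periodic orbit changes with the parameter. Can it be made uniform enough to control the whole bifurcation diagram? For instance, how far must one move the parameter to meet an attracting cycle, and how long will that cycle be? Our Main Theorem gives a polynomial answer: \emph{a parameter interval of length $\eps$ always contains a map with an attracting cycle of period $O(\eps^{-3})$}.

The key assumption, stated in \S\ref{ss:fam}, is that the maps are even and that $xf''(x)/f'(x)$ is positive and non-increasing for $x>0$. No analytic extension is needed, and the critical point may be flat.

Consider first $x^2+c$ with $-2\le c\le 1/4$. Graczyk--\'Swi\k{a}tek \cite{GS} and Lyubich \cite{Ly} proved that hyperbolic parameters are dense. Density in spaces of smooth maps is due to Kozlovski \cite{Ko} and Kozlovski--Shen--van Strien \cite{KSS}. These proofs use quasiconformal methods and state no relation between the length of an interval and the periods which occur in it. We know of no earlier polynomial bound, even for the quadratic family. One consequence of ours is a uniform rate in combinatorial rigidity: two non-hyperbolic maps whose kneading sequences agree in $n$ places have parameters within $O(n^{-1/3})$ of each other. This holds also at infinitely renormalizable parameters, with no restriction on the combinatorics.

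Let us recall what is known about transversality. Douady and Hubbard \cite{DH} showed that the multiplier is a coordinate on each hyperbolic component of the quadratic family. Monotonicity of its kneading sequence is proved in \cite{MT}, and Tsujii \cite{Ts} derived it from positive transversality. Levin, Shen and van Strien extended these results to locally defined holomorphic families with a lifting property. They treat critical relations in \cite{LSS1}, and attracting and parabolic cycles in \cite{LSS2}, which is our starting point. Their theory covers flat families such as $be^{-1/|x|^\ell}+c$, whose stochastic parameters were studied by Thunberg \cite{Th}, but it does not address density of hyperbolicity. For $|x|^\ell+c$ with real $\ell$ it gives partial results. Monotonicity of the kneading sequence in that family is the subject of the preprint \cite{BR}, which we do not use.

For the Main Theorem we need a rate, and we need it for repelling cycles. In the complex plane their multipliers do have critical points \cite{BG}, so we work on the real line. We write the velocity of an orbit as a superposition of dilations of the intervals $[-\rho,\rho]$, pulled back by first entry maps. The coefficients solve a Volterra equation, and most of the work goes into showing that its kernel is non-negative. The use of symmetric intervals together with the minimum principle goes back to Guckenheimer \cite{Gu}, and nice intervals to Martens \cite{Ma}. A piecewise linear precedent for real arguments of this kind is \cite{MV}.

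\subsection{Organisation of this paper}
The results are stated in \S\ref{s:res}. In \S\ref{s:out} we introduce the notation and formulate three steps, Theorems A, B and C, which are proved in \S\ref{s:A}--\ref{s:C}. Transversality is deduced in \S\ref{s:tr} and the Main Theorem in \S\ref{s:main}.

\section{Statement of results}\label{s:res}

\subsection{Admissible families}\label{ss:fam}
Let $\phi\colon[-R,R]\to\mathbb R$ be even and $C^1$, and $C^3$ away from $0$, with $\phi(0)=0$ and $\phi'>0$ on $(0,R]$. Assume that
$$N(x)=x\phi''(x)/\phi'(x)$$
is positive and non-increasing on $(0,R)$, and bounded by a constant times a power of $1/x$. The last condition is used only in \S\ref{s:main}. An \emph{admissible family} is one of the following:
\begin{itemize}
\item the additive family $f_t=\phi-t$, where $0<t<\phi(R)-R$;
\item the multiplicative family $f_t=R-t(\phi(R)-\phi)$, where $t>R/\phi(R)$.
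\end{itemize}
Each $f_t$ is convex, satisfies $f_t(0)<0$, and has a unique positive fixed point $B=B_t$, which is repelling. We consider only orbits in $[-B,B]$. Put
$$X=-\partial_tf_t,\qquad \tau=-X'/f_t',\qquad c_t=\frac{d}{dt}\log f_t'(B_t).$$
The function $\tau$ is constant, equal to $0$ in the additive case and to $1/t$ in the multiplicative case. In both cases
\begin{equation}\label{ct}
c_t=\tau+N(B)\,\frac{d}{dt}\log B_t>0 .
\end{equation}

\begin{example}
The following families are admissible.
\begin{itemize}
\item $|x|^\ell-t$, for any real $\ell>1$. Here $N=\ell-1$.
\item $\pi/2-t\cos x$, which is conjugate to $t\sin x$ on $[0,\pi]$. Here $N=x\cot x$.
\item $be^{-1/|x|^\ell}-t$, for $\ell>0$ and $b\ge 2e^{1+1/\ell}$. Here $N=\ell x^{-\ell}-\ell-1$ and $R^\ell=\ell/(\ell+1)$.
\end{itemize}
\end{example}

\subsection{The statement of the Main Theorem}
Let $P$ be a compact interval of parameters for which $f_t(0)\ge-B_t$, so that $f_t$ maps $[-B_t,B_t]$ into itself.

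\begin{mainthm}
For every admissible family there is a constant $C$ such that each interval of length $\eps$ in $P$ contains a parameter $t$ for which $f_t$ has a hyperbolic attracting cycle of period at most $C\eps^{-3}$. In particular, hyperbolic parameters are dense in $P$.
\end{mainthm}

\begin{coro}\label{c:rig}
Let $t,t'\in P$, and suppose that all cycles of $f_t$ and $f_{t'}$ of period at most $n$ are repelling. If $f_t^j(0)$ and $f_{t'}^j(0)$ have the same sign for $1\le j\le n$, then $|t-t'|\le Cn^{-1/3}$.
\end{coro}

\subsection{Transversality}
The proof of the Main Theorem uses the following estimate.

\begin{theorem}\label{t:tr}
Let a map $f_t$ in an admissible family have a cycle of period $q$ and multiplier $\kappa$.
\begin{enumerate}
\item If $\kappa\notin[0,1]$, then $\frac{d}{dt}\log|\kappa|\ge qc_t$.
\item If $\kappa=0$, then $\partial_tf_t^q(0)/Df_t^{q-1}(f_t(0))<0$.
\item If $\kappa=1$, then the cycle undergoes a generic saddle-node bifurcation, and the two cycles exist for larger $t$.
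\end{enumerate}
\end{theorem}

\begin{remark}
We do not claim that the exponent $3$ is optimal. Some power of $1/\eps$ is needed: at distance $\eps$ before a saddle-node bifurcation, the critical orbit takes about $\eps^{-1/2}$ steps to pass the vanished cycle. We obtain no statement about Lebesgue almost every parameter. Nor do we determine the sign of $d\kappa/dt$ for $0<\kappa<1$; for the families in \cite{LSS2} it is found there.
\end{remark}

\section{Outline of the proof}\label{s:out}
Fix $t$ and write $f=f_t$. For $x>0$ let $\nu(x)=f''(x)/f'(x)=N(x)/x$, a decreasing function. The \emph{radius} of a point is its absolute value, and the radius of a cycle is the least radius of its points. If a cycle of period $m$ has radius $\rho>0$, its multiplier is the derivative of $|f^m|$ at $\rho$. A \emph{flip} is the radius of a cycle with negative multiplier.

\subsection{Standard facts}
We refer to \cite[\S II.6, \S III.5]{MS}. The Schwarzian derivative of $f$ is $(xN'-N-N^2/2)/x^2$, which is negative for $0<|x|<B$. So $|F'|^{-1/2}$ is convex on each monotone branch $F$ of an iterate. This gives the \emph{minimum principle}: on an interval, $|F'|$ is least at an endpoint. If $\psi$ is an inverse branch, then $D=\psi''/\psi'$ satisfies $D'\ge D^2/2$. Hence $D$ is non-decreasing, and for $u\le u_1<A$,
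\begin{equation}\label{ric}
D(u_1)\le\frac{2}{A-u_1}\quad\Longrightarrow\quad D(u)\le\frac2{A-u}.
\end{equation}

By Singer's theorem there is at most one non-repelling cycle, and $0$ lies in its immediate basin. Let $\rho_0$ be its radius, and put $\rho_0=0$ if there is no such cycle. Since $f$ is even, each $x\in(0,\rho_0)$ converges to this cycle, and $|f^j(x)|>x$ for all $j\ge1$.

By Ma\~n\'e's theorem, for each $\rho_1>\rho_0$ the derivative grows at a uniform exponential rate along orbits in $\{\rho_1\le|x|\le B\}$. Consequently, the points which stay in this set for $n$ steps have exponentially small measure. Those which stay forever form a set of Hausdorff dimension less than one.

\subsection{Incoming intervals}
For $\rho\in(0,B]$ let $q(\rho)$ be the least $j\geq1$ with $|f^j(\rho)|<\rho$, or $\infty$ if there is none. Call $\rho$ \emph{nice} if its orbit stays in $[-B,B]$ and $q(\rho)=\infty$. The set $\{q<\infty\}$ is open and $q$ is locally constant on it. Its components are the \emph{incoming intervals}, and the value of $q$ on one of them is its \emph{period}.

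Let $I=(r,\beta)$ be an incoming interval of period $m$. Choose the sign so that $F=\pm f^m$ is decreasing on $I$. Then $F(\beta)=-\beta$, and $\beta$ is the radius of a repelling cycle. Either $r$ is a flip and $F(r)=r$, or $r=\rho_0$ and $F(r)=-r$. Moreover,
\begin{equation}\label{out}
|f^j(x)|>\beta\qquad\text{for }x\in I,\ 0<j<m .
\end{equation}
Indeed, $|f^j(x)|=\beta$ is impossible because $\beta$ is nice. If $|f^j(x)|\in I$, this point would come closer to $0$ after $m-j<m$ steps.

Every flip $r$ is the inner end of an incoming interval $(r,\beta)$. A repelling flip is also the outer end of an incoming interval $(s,r)$ of twice the period, the \emph{doubled interval}. We call $r$ \emph{full} if it is repelling and $s$ is again a flip. In that case $F$ is a diffeomorphism on $[s,\beta]$ and $F^2(s)=-s$. Whenever a flip $r$ is under discussion we use this notation, together with
$$\Psi=F^{-1},\qquad p=1+2/N(r),\qquad \zeta=\Psi(0),$$
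and, if $r$ is full, $\zeta'=\Psi(\zeta)\in(s,r)$.

\subsection{Branches}
An orbit $x_0,\dots,x_n$ with $x_j\neq0$ for $j<n$, together with a sign, determines an inverse branch $\psi$ of $\pm f^n$. We call it a \emph{branch of length $n$}. We regard the points $x_j$ as functions of $u=\pm x_n$ and write $D=\psi''/\psi'$. The branch continues as long as no $x_j$ with $j<n$ reaches $0$. The \emph{own branch} of an incoming interval of period $m$ is given by $f(x),\dots,f^m(x)$, for $x$ in that interval.

Suppose that a branch $W$ is cut at $x_j$ into $H=(x_0,\dots,x_j)$ and $G=(x_{j+1},\dots,x_n)$. Let $x=\Psi(u)=|x_j|$, and orient $H$ by the variable $x$. The chain rule gives
\begin{equation}\label{comp}
D_G=\frac{\Psi''}{\Psi'}+\nu(x)\Psi',\qquad D_W(u)=D_G(u)-\Psi'(u)\bigl(\nu(x)-D_H(x)\bigr).
\end{equation}

A branch is \emph{landing at $u$} if $|x_j|>|u|$ for all $j<n$. Suppose this holds for some $u\ge0$, and that $n\ge1$. Increase $u$ until, for the first time, $|x_j|=u$ for some $j<n$. This value $u^*$ is the \emph{stop}. We cut at the largest such $j$ and call the result the \emph{cut at the stop}. Then $u^*$ is the radius of a cycle of period $n-j$, and $\Psi(u)>u$ for $u<u^*$. So $u^*$ is either a flip, and then the inner end of an incoming interval, or it is the outer end of an incoming interval. In both cases $G$ is the own branch of that interval.

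\subsection{The three steps}
The first step is a sharp distortion estimate.

\begin{ThmA}
\begin{enumerate}
\item Let a branch be landing at $u\ge0$, with stop $u^*$. If $u^*$ is not a flip, then $D(u^*)\le\nu(u^*)$. If $u^*=r$ is a full flip and $u\le s$, then $D(s)\le N(r)/s$.
\item The own branch of an incoming interval $(r,\beta)$ is defined on $[-\beta,\beta]$, and $D(\beta)\le\nu(\beta)$ for both choices of sign.
\item Let $r$ be a full flip. If a branch ends at $x\in(r,\beta)$ and none of its points lies in $[-r,r]$, then $-D(x)\le 2/(p\zeta'+x)$.
\end{enumerate}
\end{ThmA}

A \emph{tour} is an orbit $x_0,\dots,x_q$ with $x_0\ne0$, $|x_0|\ge\rho_0$ and $|x_q|\le|x_0|<|x_j|$ for $0<j<q$. Fix a \emph{level} $\rho\ge|x_0|$. The times $j$ with $|x_j|\le\rho$ are the \emph{visits}, and the piece of orbit between consecutive visits $i<i'$ is a \emph{return}. The \emph{weight} of this return is
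$$N(|x_i|)-uD(u),\qquad u=|x_{i'}|,$$
where $D$ belongs to the branch $x_{i+1},\dots,x_{i'}$. Let $K(\rho)$ be the sum of the weights of all returns. We do not show that each weight is non-negative, but the sum is.

\begin{ThmB}
For every tour and every level, $K(\rho)\ge0$.
\end{ThmB}

Finally, let $\rho_1$ be the radius of a repelling cycle. For $\rho\in[\rho_1,B]$, with $x_j=f^j(\rho)$ and $q=q(\rho)$, put
\begin{equation}\label{Om}
\Omega(\rho)=\frac{1}{\rho-x_q/Df^q(\rho)}\sum_{j=0}^{q-1}\frac{X(x_j)}{Df^{j+1}(\rho)} .
\end{equation}
If $q=\infty$, the term $x_q/Df^q(\rho)$ is omitted. If $\rho=\rho(t)$ is the radius of a repelling cycle, then $\Omega(\rho)=\frac{d}{dt}\log\rho(t)$.

\begin{ThmC}
The function $\Omega$ is absolutely continuous on $[\rho_1,B]$, and almost everywhere
$$-\rho\,\Omega'(\rho)\ge\tfrac12\,c_t\,q(\rho).$$
\end{ThmC}

So as $t$ increases, inner cycles catch up with outer ones, at a rate proportional to the return times between them. In \S\ref{s:main} we show that this cannot continue for long unless a short cycle is born.

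\section{Distortion of landing branches}\label{s:A}
In this section we prove Theorem A. We begin with an inequality which comes from comparison with M\"obius maps.

\begin{lemma}\label{l:mob}
Let $r$ be a full flip, and suppose that Theorem A(2) holds for $(r,\beta)$. Let $(u,w)=(0,\zeta')$, or let $(u,w)=(r,s)$ and assume $ps>r$. Put $x=\Psi(u)$, $k=-\Psi'(u)$ and $2a=\Psi''(u)/\Psi'(u)$. Then
\begin{equation}\label{mob}
a+\frac{k}{pw+x}\le\frac1{pw-u}.
\end{equation}
\end{lemma}

\begin{proof}
By the minimum principle $k\le1$, so \eqref{mob} holds if $a\le0$. Assume $a>0$. The own branch $G$ satisfies $D_G(\beta)\le N(r)/\beta=2/(p\beta-\beta)$. Since $N(x)\le N(r)$, formulas \eqref{ric} and \eqref{comp} give
\begin{equation}\label{hyp}
a\le\frac1{p\beta-u}+\frac{k}{px-x}.
\end{equation}
Put $\xi=x+k/a$, $\eta=u+1/a$ and
$$L(y,z)=(\xi-y)(\eta-z)-k/a^2=b-\eta y-\xi z+yz .$$
The curve $L=0$ is the graph of the M\"obius map $\Phi$ which osculates $F$ at $x$. On $(-\infty,\xi)$ this map is decreasing and concave. There $|F'|\le|\Phi'|$, because $|F'|^{-1/2}$ lies above its tangent line. So the solution $\hat\beta\in(x,\xi)$ of $\Phi(\hat\beta)=-\hat\beta$ satisfies $\hat\beta\le\beta$, and $\Phi(w)\ge F(w)$. We claim that
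\begin{equation}\label{cl}
x\,\Phi(w)\ge\hat\beta w .
\end{equation}

In the first case $\Phi(x)=0$ and $\Phi(w)\ge F(\zeta')=x$. Concavity gives $\Phi(w)/(x-w)\le\hat\beta/(\hat\beta-x)$. Hence $x\Phi(w)\ge\hat\beta(\Phi(w)-x+w)\ge\hat\beta w$.

In the second case $x=r=\Phi(r)$. Let $Y=\Phi^{-1}(-s)$. Since $F(F(s))=-s$, we have $Y\le F(s)\le\Phi(s)$. With $\lambda=(r+s)/(Y-r)$, concavity gives
$$\frac{Y-r}{r-s}\le\lambda\le\frac{\hat\beta+r}{\hat\beta-r}.$$
The first inequality says $s(\lambda^2+1)\le r(\lambda^2-1)$, which is equivalent to $(\lambda-1)Y\ge(\lambda+1)s$. The second says $(\lambda-1)\hat\beta\le(\lambda+1)r$. Together they give $\hat\beta s\le rY$, and \eqref{cl} follows.

Now \eqref{cl} means $L(w,\hat\beta w/x)\ge0$. Inequality \eqref{hyp} remains true with $\hat\beta$ in place of $\beta$, and then it means $L(px,p\hat\beta)\le0$. Therefore
$$(px-w)(b-pw\hat\beta)=px\,L(w,\hat\beta w/x)-w\,L(px,p\hat\beta)\ge0 .$$
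So $b\ge pw\hat\beta$. Since $L(\hat\beta,-\hat\beta)=0$, we have $L(-y,y)=(y+\hat\beta)(b/\hat\beta-y)$. Thus $L(-pw,pw)\ge0$, which is \eqref{mob}.
\end{proof}

\begin{proof}[Proof of Theorem A]
We prove the three statements together by induction on the length of the branch. For length $0$ we have $D=0$. We shall use the following consequence of (1):
\begin{itemize}
\item[$(*)$] if a branch is landing at $u\geq0$, and $\rho\in[u,u^*)$ is the radius of a repelling cycle, then $D(\rho)\le\nu(\rho)$.
\end{itemize}
This is clear if $u^*$ is not a flip. If $u^*=r$ is a flip, then $\rho\le s$ because $\rho$ is nice. So $s>\rho_0$, the flip $r$ is full, and $D(\rho)\le D(s)\le N(r)/s\le\nu(\rho)$.

\smallskip
\emph{Statement (1) when the stop is not a flip.} Cut at the stop $\beta=u^*$. For $u$ slightly less than $\beta$, the branch $H$ is landing at $\Psi(u)$. Either it has length $0$, or its stop is at least $\beta$. So $D_H(\beta)\le\nu(\beta)$ by induction or by $(*)$. Also $D_G(\beta)\le\nu(\beta)$ by (2). Since $\Psi'>0$, \eqref{comp} gives $D_W(\beta)\le\nu(\beta)$.

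\smallskip
\emph{A reduction at a flip.} Let $W$ have as its stop a repelling flip $r$ of period $m$, and put $k=-\Psi'(r)<1$. Call $W$ \emph{entering} if, for $u$ slightly less than $r$, no $x_j$ with $j<n$ lies in $[-r,r]$.

If $W$ is not entering, then $|x_{n-2m}|=\Psi^2(u)$. Cut there. The last part is the own branch of the doubled interval, and the first part $W'$ is landing at $\Psi^2(u)$. By (2) and \eqref{comp},
$$D_W(r)\le\nu(r)+k^2\bigl(D_{W'}(r)-\nu(r)\bigr).$$
Either the stop of $W'$ is $r$, or $D_{W'}(r)\le\nu(r)$ by $(*)$ or because $W'$ has length $0$. It follows that
\begin{itemize}
\item[$(**)$] a bound $D(r)\le A$ with $A\ge\nu(r)$ holds for all branches with stop $r$, once it holds for the entering ones.
\end{itemize}

\smallskip
\emph{Statement (1) when the stop is a full flip.} We must show that $D(s)\le2/(ps-s)$. The branch is defined up to $r$, so $D(s)\le2/(r-s)$ by $D'\ge D^2/2$. This suffices if $ps\le r$.

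If $ps>r$, it is enough by \eqref{ric} to prove $D(r)\le2/(ps-r)$. By $(**)$ we may assume that $W$ is entering. Cut at the stop. Then (3) applies to $H$, and by continuity it holds at $x=r$. By \eqref{comp} and Lemma \ref{l:mob},
$$D_W(r)=2a-kD_H(r)\le2a+\frac{2k}{ps+r}\le\frac2{ps-r}.$$

\smallskip
\emph{Statement (3).} Suppose first that all earlier points lie outside $[-\beta,\beta]$. As $\beta$ is nice, they stay outside while the endpoint moves in $(-\beta,\beta)$. So, with the opposite sign, the stop is at least $\beta$. By $(*)$ the branch with the opposite sign satisfies $D(r)\le\nu(r)=2/(pr-r)$. Applying \eqref{ric} to it at $-x$ gives $-D(x)\le2/(pr+x)$, which suffices.

Otherwise, cut at the last earlier point with radius in $(r,\beta)$. By \eqref{out}, $G$ is the own branch, and $F$ sends this radius to $-x$. Use the variable $u$ of $\Psi$, so that the present position is $u=-x$, and move it to $u=0$. No point of $H$ meets $\pm r$ on the way, since the orbit of $r$ avoids $\pm(r,\beta)$. By induction, \eqref{comp} and Lemma \ref{l:mob},
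$$D_W(0)\le2a+\frac{2k}{p\zeta'+\zeta}\le\frac2{p\zeta'}.$$
By \eqref{ric}, $D_W(-x)\le2/(p\zeta'+x)$. Reversing the sign gives (3).

\smallskip
\emph{Statement (2).} By \eqref{out} and the niceness of $\beta$, the own branch extends to $[-\beta,\beta]$, and with either sign its stop is at least $\beta$. So (1) or $(*)$ applies, unless the stop is $\beta$ and $\beta$ is a flip. In that case the interval is the doubled interval of $\beta$. Both parts of the cut at the stop are then the own branch $G$ of the incoming interval with inner end $\beta$. With $k=-\Psi'(\beta)<1$, \eqref{comp} and induction give
$$\nu(\beta)-D(\beta)=(1-k)\bigl(\nu(\beta)-D_G(\beta)\bigr)\ge0 .\qedhere$$
\end{proof}

\section{Positivity of the kernel}\label{s:B}
In this section we prove Theorem B. Fix a tour and a level $\rho$. We shall see that a negative weight can occur only when a return ends just inside a flip, and that the returns which follow compensate for it.

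\subsection{Returns near a flip}
Let $r$ be a repelling flip and put $g=F\circ F$. As $x$ decreases from $r$, the map $F$ remains a diffeomorphism until $F(x)=\Psi(-r)$ or $x=0$. Call this point $e$. So $F$ maps $(e,r)$ into $(r,\beta)$, and $g$ maps it into $(-r,r)$. At the other times up to the second application of $F$, the orbit is outside $[-\beta,\beta]$. If $e>0$, then $r$ is full and $e<s$. If $r$ is not full, then $g>0$ on $(0,r)$. Put
$$\sigma(u)=\frac{p(r-u)}{pr-u},\qquad\text{so that}\qquad N(r)-\frac{2u}{pr-u}=N(r)\sigma(u).$$
By Theorem A(2) and \eqref{ric}, the own branches of $(r,\beta)$ and $(s,r)$ satisfy, for both signs,
\begin{equation}\label{own}
D(u)\le\frac{2}{pr-u}\qquad(0\le u\le r).
\end{equation}

\begin{lemma}\label{l:pass}
Suppose that the tour has a visit of radius $y\in(e,r)$, and let $y'$ be the radius of the next visit in $(-r,r)$. Then $y'$ is reached by iterating $|g|$. Assume that all these iterates except the first start at points where $g\ge0$. Then the one or two returns between the two visits have non-negative weights, with sum at least $N(r)\sigma(y')$.
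\end{lemma}

\begin{proof}
Suppose there is one return. By \eqref{comp}, the bound \eqref{own} passes from each step of $|g|$ to the next. Indeed, the later steps preserve orientation, and $2/(pr-x)\le\nu(x)$ for $0<x<r$. As $N(y)\ge N(r)$, the weight is at least $N(r)\sigma(y')$.

Two returns occur only if $x=F(y)\le\rho$. Both then follow the own branch of $(r,\beta)$, and their weights are $N(y)-xD(x)$ and $N(x)-y'D(y')$, for suitable signs. By Theorem A(2), each subtracted term is at most $N(\beta)\le N(x)$, so both weights are non-negative. By \eqref{own}, their sum is at least $N(y)-y'D(y')\ge N(r)\sigma(y')$.
\end{proof}

\begin{lemma}\label{l:neg}
Suppose that a return has negative weight and ends at radius $u$. Then the stop of its branch is a flip $r$ with $e>0$, the return starts at radius at most $e$, and $s<u<r$.
\end{lemma}

\begin{proof}
Let the return start at radius $y$. A branch of length $0$ has positive weight, so we may cut at the stop. Then $\Psi(u)>\rho\ge y$. If the stop is not a flip, then $u^*>\Psi(u)>y$, and $uD(u)\le u\nu(u^*)\le N(y)$ by Theorem A(1).

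So the stop is a flip $r$, and $\Psi(u)\in(r,\beta)$. By \eqref{out}, a return starting in $(r,\beta)$ has no intermediate point with radius in $(r,\beta)$. Also $y\ne r$, since $r$ is nice and $u<r$. Thus $\rho_0\le y<r$, and $r$ is repelling. If $r$ is full and $u\le s$, then $uD(u)\le N(r)\le N(y)$ by Theorem A(1). So either $u>s$ or $r$ is not full.

Suppose $y>e$. The return is not the own branch of $(r,\beta)$, whose stop is at least $\beta$. So it consists of iterates of $|g|$. Lemma \ref{l:pass} applies to it. This is clear if $r$ is not full. If $r$ is full, a later step starting at a point where $g<0$ starts above $\rho>s$. It would land below $s$ and end the return, contrary to $u>s$. Hence the weight is non-negative, a contradiction. So $0<y\le e$.
\end{proof}

\subsection{The size of a negative weight}
Let $r$ be a flip with $e>0$, and rescale so that $r=1$. Write
$$N=N(r),\quad \ell=N+1,\quad \gamma=1+\frac1\ell=\sigma(-1),\quad k=-\Psi'(1),\quad \chi=\sigma(\zeta'),\quad \delta=\frac{\gamma\chi}{1-k^2}.$$
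Thus $p=(\ell+1)/(\ell-1)$ and $0<k<1$.

\begin{lemma}\label{l:size}
We have
\begin{equation}\label{conv}
\sigma(\Psi^2u)\ge k^2\sigma(u)\ \text{ on }[-1,1],\qquad k^2\le\chi,\qquad\gamma\chi\le\sigma(e)\le1 .
\end{equation}
A return with stop $r$ which starts inside $r$ and ends at radius $u$ has weight at least $-N\bigl(\delta-(1+\delta)\sigma(u)\bigr)$.
\end{lemma}

\begin{proof}
The map $h=\sigma\circ\Psi^2\circ\sigma^{-1}$ on $[0,\gamma]$ has non-negative Schwarzian derivative, $h(0)=0$ and $h'(0)=k^2$. By \eqref{comp} and \eqref{own}, the ratio $(\Psi^2)''/(\Psi^2)'$ at $1$ is at most $N(1-k^2)$. Also $\sigma''(1)/\sigma'(1)=N$ and $\sigma'<0$. Hence $h''(0)\ge0$. Since $h''/h'$ is non-decreasing, $h$ is convex. As $h(1)=\chi$ and $h(\gamma)=\sigma(e)$, this gives \eqref{conv}.

We next show that every branch with stop $r$ satisfies
\begin{equation}\label{D1}
D(1)\le N(1+\delta).
\end{equation}
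By $(**)$ we may assume that it is entering. Cut at the stop, and write $D_G(1)=N(1-\gamma\theta)$, where $\theta\ge0$ by \eqref{own}. Put $\Delta=\ell(\ell+1)-(\ell^2+1)\chi$. Then $\Delta\ge\ell^2(1-\chi)$, and $\Delta\ge2\ell^2/(\ell+1)\ge1$ because $\chi\le1/\gamma$. Since $\zeta'=p(1-\chi)/(p-\chi)$, Theorem A(3) gives
$$N-D_H(1)\le N+\frac2{p\zeta'+1}=N\gamma\Bigl(1+\frac\chi\Delta\Bigr).$$
So by \eqref{comp},
\begin{equation}\label{D2}
D(1)/N-1\le\gamma\bigl(k-\theta+k\chi/\Delta\bigr).
\end{equation}

We claim that
\begin{equation}\label{th}
(1-k^2)(k-\theta)\le k^2-k^3/\ell^2 .
\end{equation}
This is clear if $\theta\ge k/(1+k)$. Otherwise $\theta<1/2$, and by \eqref{comp},
$$a=\frac{\Psi''(1)}{2\Psi'(1)}=\frac{1-\gamma\theta+k}{p-1}>0 .$$
As in Lemma \ref{l:mob}, the M\"obius map osculating $F$ at $1$ takes the value $-\beta$ at a point not beyond $\beta$. This means
$$k\le(\beta-1)\Bigl(a+\frac1{\beta+1}\Bigr).$$
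The right side increases with $\beta$. On the other hand, $D_G(1)\le2/(p\beta-1)$ gives $\beta\le(p-\gamma\theta)/(p-p\gamma\theta)$. Substituting this value, we obtain
$$k(1-2\theta)(1-\theta)\le\theta\bigl(1-2\theta+(1-\ell^{-2})\theta^2\bigr).$$
Using $\theta<k/(1+k)$, we get
$$(1+k)(k-\theta)\le k^2+(1-\ell^{-2})\frac{\theta^3}{1-2\theta}\le k^2+(1-\ell^{-2})\frac{k^3}{1-k},$$
which is \eqref{th}.

The two lower bounds for $\Delta$ give
$$\frac{(1-k^2)\chi}{\Delta}=\frac{k^2(1-\chi)+(\chi-k^2)}{\Delta}\le\frac{k^2}{\ell^2}+\chi-k^2 .$$
With \eqref{th}, this yields $(1-k^2)(k-\theta+k\chi/\Delta)\le k^2+k(\chi-k^2)\le\chi$. So \eqref{D2} implies \eqref{D1}.

Finally, \eqref{D1} and \eqref{ric} give $D(u)\le2(1+\delta)/(p-u)$. Hence $uD(u)\le N(1+\delta)(1-\sigma(u))$, and the bound on the weight follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Take a return with negative weight, ending at radius $u$. We use Lemmas \ref{l:neg} and \ref{l:size}, with their notation. The return starts in $[-e,e]$, so the tour ends in $[-e,e]$, while $u>s>e$. We shall find a block of returns immediately after it, all of non-negative weight, whose sum makes up for its weight. Such blocks contain no negative return, so they are disjoint, and the theorem follows.

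\emph{Case 1: $\rho<\zeta'$.} Then $\sigma(u)\ge\chi$. Since $k^2\le\chi$, the negative weight is at least
$$-N\bigl(\delta(1-\chi)-\chi\bigr)\ge-N(\gamma-1)\chi\ge-N\chi .$$
The next return is one step of $|g|$, and it lands below $s$. By Lemma \ref{l:pass} its weight is at least $N\sigma(s)\ge N\chi$.

\emph{Case 2: $\rho\ge\zeta'$.} Put $E(y)=(\gamma\chi-\sigma(y))/(1-k^2)$. Since $1+\delta\ge1/(1-k^2)$, the negative weight is at least $-NE(u)$. Let $u=y_0,y_1,\dots,y_J$ be the radii of the successive visits in $(-1,1)$, up to the first one with $y_J\le e$. Since $g\ge0$ on $[\zeta',1)$, Lemma \ref{l:pass} applies. So the returns between $y_i$ and $y_{i+1}$ have non-negative weights, with sum at least $N\sigma(y_{i+1})$. We claim that
\begin{equation}\label{tel}
E(y_i)\le\sigma(y_{i+1})+\max\{E(y_{i+1}),0\}.
\end{equation}
If $y_i\ge\zeta'$, then $y_i=\Psi^2(y_{i+1})$, and \eqref{tel} follows from the first inequality in \eqref{conv}. If $y_i<\zeta'$, then $\sigma(y_i)\ge\chi\ge k^2$. So $E(y_i)\le(\gamma\chi-k^2)/(1-k^2)\le\gamma\chi$, while the right side of \eqref{tel} is always at least $\gamma\chi$.

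By \eqref{conv}, $E(y_J)\le0$. Summing \eqref{tel} shows that the block has weight at least $NE(u)$.
\end{proof}

\section{The Volterra equation}\label{s:C}
In this section we prove Theorem C. Constants here may depend on $f$ and $\rho_1$. A \emph{velocity} along an orbit is a solution of the linearized equation
\begin{equation}\label{vel}
v_{j+1}=f'(x_j)v_j-X(x_j).
\end{equation}
If $q=q(\rho)<\infty$, then $\Omega=\Omega(\rho)$ is the number for which there is a velocity with $v_0=\Omega x_0$ and $v_q=\Omega x_q$.

Both ends of an incoming interval in $[\rho_1,B]$ are repelling. By the minimum principle and Ma\~n\'e's theorem, $|F'|\ge\lambda>1$ on all these intervals, for some $\lambda$. So the denominator in \eqref{Om} lies between $(1-1/\lambda)\rho$ and $2\rho$.

\subsection{Regularity}
Consider the velocity with $v_q=\Omega x_q$ as a function of $x_0$, with $\Omega$ held constant. Differentiating \eqref{vel} gives
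\begin{equation}\label{S}
\frac{dv_0}{dx_0}=\Omega-S,\qquad\text{where}\quad S=\sum_{j=0}^{q-1}\Bigl(\tau+N(|x_j|)\frac{v_j}{x_j}\Bigr).
\end{equation}
Put $\omega=-\Omega'$. Differentiating the relation $v_0=\Omega(\rho)\rho$ on an incoming interval, we obtain
\begin{equation}\label{om}
\omega(\rho)\bigl(\rho-x_q/Df^q(\rho)\bigr)=S .
\end{equation}
By uniform expansion the $v_j$ are bounded. So $|\omega|\le Cq$, and this bound is integrable.

The function $\Omega$ is continuous at a nice point $\rho$. If $\rho_i\to\rho$ and $q(\rho_i)\to\infty$, this follows from uniform convergence of the series. If $q(\rho_i)=m$ for all $i$, then $|f^m(\rho)|=\rho$, and \eqref{Om} with $q=m$ is the sum of that series.

On the nice points $\Omega$ is H\"older continuous with every exponent less than $1$. Indeed, two nice points at distance $d$ stay close for $n=O(\log(1/d))$ steps. The first $n$ terms of the series have derivative $O(n)$, and the remainder is $O(d)$. The nice points form a set of dimension less than $1$, so their image under $\Omega$ has measure zero. It follows that $|\Omega(a)-\Omega(b)|\le\int_a^b|\omega|$, and $\Omega$ is absolutely continuous.

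\subsection{Sweeping the levels}
Take a tour and a level $\rho\ge\max\{|x_0|,\rho_1\}$. At the visits put $v_j^\rho=\Omega(\rho)x_j$. At the other times define $v^\rho_j$ from $v^\rho_{j+1}$ by \eqref{vel}. Let $S^\rho$ be the sum in \eqref{S} formed with $v^\rho$.

\begin{lemma}\label{l:sw}
We have $\displaystyle S^\rho=q\tau+\Omega(B)\sum_{j=0}^{q-1}N(|x_j|)+\int_\rho^B\omega(\rho')K(\rho')\,d\rho'$.
\end{lemma}

\begin{proof}
The formula is clear for $\rho=B$. The radii $|x_1|,\dots,|x_{q-1}|$ are distinct. At $\rho=|x_j|$, the definition of $\Omega(|x_j|)$ says that \eqref{vel} holds at time $j$ as well. Hence $v^\rho$ is continuous in $\rho$.

Between these radii $\partial_\rho v^\rho=-\omega(\rho)z$, where $z_j=x_j$ at the visits and $z_j=z_{j+1}/f'(x_j)$ at the other times. For a return from time $i$ to time $i'$, the chain rule gives
$$\sum_{j=i}^{i'-1}N(|x_j|)\frac{z_j}{x_j}=N(|x_i|)+x_{i'}\sum_{j=i+1}^{i'-1}\frac{f''(x_j)}{f'(x_j)\,Df^{i'-j}(x_j)}=N(|x_i|)-uD(u).$$
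This is the weight of the return. So $\partial_\rho S^\rho=-\omega(\rho)K(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Apply Lemma \ref{l:sw} to the tour $\rho,f(\rho),\dots,f^{q(\rho)}(\rho)$ at the level $\rho$. Then $S^\rho$ is the right side of \eqref{om}. By \eqref{ct}, the first two terms in Lemma \ref{l:sw} add up to at least $qc_t$.

By Theorem B and uniform expansion, $0\le K\le Cq$. So the negative part of $\omega$ satisfies
$$\omega^-(\rho)\le Cq(\rho)\int_\rho^B\omega^- .$$
Since $q$ is integrable, Gronwall's lemma gives $\omega\ge0$. Therefore, for every tour and level as above,
\begin{equation}\label{low}
S^\rho\ge qc_t .
\end{equation}
The theorem now follows from \eqref{om}.
\end{proof}

\section{Transversality}\label{s:tr}
\begin{proof}[Proof of Theorem \ref{t:tr}]
If $\kappa\ne0,1$, let $v$ be the actual velocity of the cycle. Then $\frac d{dt}\log|\kappa|$ is the sum $S$ in \eqref{S}. For a repelling cycle, take $\rho_1$ to be its radius. Then $S=S^{\rho_1}$, and (1) follows from \eqref{low}.

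\smallskip
\emph{The case $-1\le\kappa\le0$.} Here $\rho_0$ is the inner end of an incoming interval $(\rho_0,\beta)$ of period $q$. For $x$ in this interval consider the tour starting at $x$. Let $v$ be the velocity with $v_q=\Omega(\beta)x_q$, and put
$$Z(x)=f'(x)\bigl(v_0-\Omega(\beta)x\bigr).$$
Then $Z(\beta)=0$. By \eqref{S} and \eqref{low}, $Z'=-f'S^\beta<0$. So $Z(\rho_0+)>0$.

If $\kappa=0$, this limit equals $-\partial_tf^q_t(0)/Df^{q-1}(f(0))$, which proves (2). If $\kappa<0$, the relative speed of $\rho_0$ exceeds $\Omega(\beta)$ by
$$d=\frac{Z(\rho_0)}{f'(\rho_0)\rho_0(1-1/\kappa)}>0 .$$
The computation in Lemma \ref{l:sw} then gives $S=S^\beta+dK(\rho_0)\ge qc_t$. This completes the proof of (1).

\smallskip
\emph{The case $\kappa=1$.} Let $F=|f^q|$ near $\rho_0$. The branch $f(\rho_0),\dots,f^q(\rho_0)$ is landing at $\rho_0$, and we claim that $D(\rho_0)<\nu(\rho_0)$. If its stop is not a flip, or is a flip with $s>\rho_0$, this follows from Theorem A(1). If the stop is a flip with $s=\rho_0$, then the branch is the own branch of the doubled interval, and Theorem A(2) applies. By \eqref{comp}, $F''(\rho_0)=\nu(\rho_0)-D(\rho_0)>0$.

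Let $\Theta(x)=\sum_{j<q}X(f^j(x))/Df^{j+1}(x)$, so that $\partial_tF=-F'\Theta$. It remains to show that $\Theta(\rho_0)>0$. As $\rho\downarrow\rho_0$ we have $q(\rho)\ge c/(\rho-\rho_0)$. So the ends of incoming intervals accumulate at $\rho_0$, and $\Omega(\rho)\to\infty$ by Theorem C.

Take a nice point $y_0>\rho_0$ close to $\rho_0$, and define $y_i\downarrow\rho_0$ by $F(y_{i+1})=y_i$. These points are nice, and $V_i=\Omega(y_i)y_i$ satisfies $V_{i+1}=\Theta(y_{i+1})+V_i/F'(y_{i+1})$. If $\Theta(\rho_0)\le0$, then with $d=y_{i+1}-\rho_0$ we get
$$V_{i+1}\le Cd+V_i/(1+cd).$$
This makes $V_i$ bounded, a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{s:main}
In this section $c$ and $C$ denote positive constants which depend only on the family and on $P$. Let $M\ge2$ be an upper bound for $f_t'(B_t)$ on $P$. We may assume that $\eps$ is small.

By Theorem \ref{t:tr}, a neutral cycle becomes attracting, with the same period, at nearby parameters. So it suffices to derive a contradiction from the following assumption, when $Q=\lceil A\eps^{-3}\rceil$ and $A$ is large:
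\begin{quote}
for all $t$ in $[t_0,t_1]\subset P$, where $t_1-t_0=\eps$, all cycles of period at most $Q$ are repelling.
\end{quote}
These cycles persist over $[t_0,t_1]$, and their radii keep their order. Let $r=r(t)$ be the least of these radii, and let $m$ be the period of its cycle. An incoming interval of period at most $Q$ has its inner end at the radius of such a cycle. Therefore
\begin{equation}\label{gap}
|f^j(x)|>x\qquad\text{for }0<x<r,\ 1\le j\le Q .
\end{equation}
There is an incoming interval of period $m$ or $2m$ just inside $r$, so $m>Q/2$. Theorem C applies on $[r,B]$ for all $t\in[t_0,t_1]$.

\subsection{The radius $r$ is not too small}
Let $B_*=\min_PB_t$ and $\Lambda(\rho)=\int_\rho^{B_*}N(x)\,dx/x$. For $\rho$ in an incoming interval in $[r,B]$ we have $1<|Df^q(\rho)|\le e^{-\Lambda(\rho)}M^q$, if $\rho<B_*$. So $q(\rho)\ge c\Lambda(\rho)$. As long as $r<B_*$, Theorem C and the monotonicity of $N$ give
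$$-\frac{d}{dt}\Lambda(r)=N(r)\Omega(r)\ge c\int_r^{B_*}\Lambda(\rho)N(\rho)\frac{d\rho}\rho=\frac c2\Lambda(r)^2 .$$
Hence $\Lambda(r)\le C/\eps$ for $t\ge t_0+\eps/2$. Now $N$ is bounded below near $0$, and bounded above by a power of $1/x$. Also $f'(x)\ge f'(r)(x/r)^{N(r/2)}$ on $[r/2,r]$. It follows that, for these $t$,
\begin{equation}\label{size}
r\ge e^{-C/\eps},\qquad f(r)-f(0)\ge e^{-C/\eps},\qquad |f''(x)|\le e^{C/\eps}\ \text{ for }|x|\ge r/2 .
\end{equation}

\subsection{Long return times are rare}
For $k\le Q$ let $E_k=\{\rho\in[r,B]:q(\rho)>k\}$. This is a finite union of intervals, whose endpoints are radii of cycles which persist over $[t_0,t_1]$. By Theorem C its logarithmic length $L_k$ satisfies $dL_k/dt\le-ckL_k$. We integrate this over the second half of the parameter interval and use \eqref{size}.

From now on let $t=t_1$. We obtain
\begin{equation}\label{tail}
|E_k|\le C\eps^{-1}e^{-ck\eps}.
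\end{equation}
By Theorem \ref{t:tr}(1) and the minimum principle, on each incoming interval of period $q\le Q$,
\begin{equation}\label{exp}
|F'|\ge e^{cq\eps}.
\end{equation}

\begin{lemma}\label{l:trap}
Let $k\le Q/12$, and let $H\subset[r,B]$ be an interval on which $f^j\ne0$ for $j\le Q/2$. Then either $H$ lies in the closure of an incoming interval of period at most $k$, or
$$|H|\le\eta_k:=C\eps^{-1}e^{-ck\eps}.$$
\end{lemma}

\begin{proof}
Suppose that the first alternative fails. Each incoming interval of period at most $k$ contains a zero of its map $F$. So $H$ meets at most two of them, each in an interval $H'$ adjacent to an endpoint. By \eqref{tail}, it suffices to estimate $|H'|$.

If $H'$ is adjacent to the outer end, then so is its image under $|F|$. This image is in the same incoming interval as long as it avoids the zero of $F$. If $H'$ is adjacent to the inner end, then $F(H')$ is adjacent to the outer end of the doubled interval, and the same argument applies there. In both cases \eqref{exp} can be iterated for a total time of at least $Q/2-4k\ge2k$. So $|H'|\le Be^{-2ck\eps}$.
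\end{proof}

\subsection{An early return}
Let $J=(0,r)$. By \eqref{gap}, $f^j\ne0$ on $J$ for $j\le Q$. Choose $k\le C\eps^{-2}$ with $\eta_k<|f(J)|$, which is possible by \eqref{size}.

As long as the radii of an iterate of $J$ lie in $[r,B]$, Lemma \ref{l:trap} places them in a single incoming interval of period at most $k$. Its map $F$ then expands them as in \eqref{exp}. Lengths are bounded by $B$, so this cannot go on for longer than $C\eps^{-2}$ steps. Hence there are $n\le C\eps^{-2}$ and $x\in J$ with $|f^n(x)|<r$.

The map $F_0=|f^n|$ is monotone on $[0,r]$. Since $r$ is nice and $n<m$, we have $F_0(r)>r$. So $F_0$ is increasing, and $H=(r,F_0(r))$ is contained in $F_0(J)$. Thus $f^j\ne0$ on $H$ for $j\le Q-n$.

Apply Lemma \ref{l:trap} to $H$ with $k=\lfloor Q/12\rfloor$. The first alternative would make $r$ the endpoint of an incoming interval of period at most $k$, contrary to $m>Q/2$. Therefore
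\begin{equation}\label{tiny}
0<F_0(r)-r\le\eta:=C\eps^{-1}e^{-cQ\eps}.
\end{equation}

\subsection{Completion of the proof}
By \eqref{size}, and because $|Df^j|\le M^n$ for $j\le n$, there is $\theta=e^{-C\eps^{-2}}$ such that $F_0$ is an increasing diffeomorphism on $[r-\theta,r+\theta]$ with $|F_0''|\le1/\theta$. Put $h=\theta/(2Q)$. If $A$ is large, then $\eta\le h/(4Q)$.

By \eqref{gap}, $F_0(r-h)>r-h$. Taylor's formula and \eqref{tiny} give $F_0'(r)-1\le\eta/h+h/(2\theta)$. Hence
$$F_0(x)-x\le2\eta+h^2/\theta\le h/Q\qquad\text{for }x\in[r,r+h].$$
So the points $F_0^j(r)$ with $j\le Q$ form a strictly increasing sequence in $[r,r+h]$. In particular $|f^{nm}(r)|=F_0^m(r)>r$. But $|f^m(r)|=r$, so $|f^{nm}(r)|=r$. This contradiction proves the Main Theorem. \qed

\begin{proof}[Proof of Corollary \ref{c:rig}]
Suppose that $t'-t>Cn^{-1/3}$ with $C$ large. Then some parameter between $t$ and $t'$ has an attracting cycle of period at most $n$.

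If its multiplier is negative, follow it as the parameter decreases. The modulus of the multiplier then decreases, by Theorem \ref{t:tr}(1). If its multiplier is positive, follow it as the parameter increases. The multiplier cannot reach $1$, because by Theorem \ref{t:tr} saddle-node and period-doubling bifurcations create cycles only in the direction of increasing parameter. The cycle is not attracting at $t$ or $t'$, so in both cases the multiplier passes through $0$.

Thus $0$ is periodic, with period at most $n$, for some parameter between $t$ and $t'$. By Theorem \ref{t:tr}(2), all such parameters change the first $n$ kneading symbols in the same direction in the signed lexicographic order; compare \cite{Ts,LSS1}. So these symbols differ at $t$ and $t'$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} A. Belova and I. Gorbovickis, \emph{Critical points of the multiplier map for the quadratic family}, arXiv:1902.10444.
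\bibitem{BR} M. Benedicks and A. Rodrigues, \emph{Topological entropy for power-law unimodal maps}, arXiv:2605.12238.
\bibitem{DH} A. Douady and J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. Orsay, 1984--85.
\bibitem{GS} J. Graczyk and G. \'Swi\k{a}tek, \emph{Generic hyperbolicity in the logistic family}, Ann. of Math. 146 (1997), 1--52.
\bibitem{Gu} J. Guckenheimer, \emph{Sensitive dependence to initial conditions for one dimensional maps}, Comm. Math. Phys. 70 (1979), 133--160.
\bibitem{Ko} O. Kozlovski, \emph{Axiom A maps are dense in the space of unimodal maps in the $C^k$ topology}, Ann. of Math. 157 (2003), 1--43.
\bibitem{KSS} O. Kozlovski, W. Shen and S. van Strien, \emph{Density of hyperbolicity in dimension one}, Ann. of Math. 166 (2007), 145--182.
\bibitem{LSS1} G. Levin, W. Shen and S. van Strien, \emph{Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps}, arXiv:1902.06732.
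\bibitem{LSS2} G. Levin, W. Shen and S. van Strien, \emph{Transversality in the setting of hyperbolic and parabolic maps}, arXiv:1901.09941.
\bibitem{Ly} M. Lyubich, \emph{Dynamics of quadratic polynomials, I--II}, Acta Math. 178 (1997), 185--297.
\bibitem{Ma} M. Martens, \emph{Distortion results and invariant Cantor sets of unimodal maps}, Ergodic Theory Dynam. Systems 14 (1994), 331--349.
\bibitem{MS} W. de Melo and S. van Strien, \emph{One-dimensional dynamics}, Springer, 1993.
\bibitem{MT} J. Milnor and W. Thurston, \emph{On iterated maps of the interval}, Lecture Notes in Math. 1342, Springer, 1988, 465--563.
\bibitem{MV} M. Misiurewicz and E. Visinescu, \emph{Kneading sequences of skew tent maps}, Ann. Inst. H. Poincar\'e Probab. Statist. 27 (1991), 125--140.
\bibitem{Th} H. Thunberg, \emph{Positive exponent in families with flat critical point}, Ergodic Theory Dynam. Systems 19 (1999), 767--807.
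\bibitem{Ts} M. Tsujii, \emph{A simple proof for monotonicity of entropy in the quadratic family}, Ergodic Theory Dynam. Systems 20 (2000), 925--933.
\end{thebibliography}

\end{document}
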